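\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
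\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\tw}[1]{\langle #1 \rangle}

\begin{document}

\title[Seshadri constants, elliptic curves, and syzygies]{Seshadri constants, elliptic curves, and syzygies of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Lazarsfeld, Pareschi and Popa \cite{LPP}, extending work of Hwang and To \cite{HT}, proved that an ample line bundle $L$ on a complex abelian variety $A$ of dimension $g$ satisfies property $(N_p)$ if its Seshadri constant exceeds $(p+2)g$. The aim of this paper is to remove the factor $g$ when $p$ is large compared with the dimension. The bound that remains is the best possible.

Recall that the Seshadri constant $\eps(A,L)$ is the infimum of the ratios $(L\cdot C)/\mult_0C$ over the curves $C\subseteq A$ through the origin. Property $(N_p)$ asks that $L$ define a projectively normal embedding whose minimal free resolution is linear for $p$ steps. See \cite[\S 1.8.D and Chapter 5]{PAG} for both notions.

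We prove the following.

\begin{theoremalpha}\label{A}
For each $g$ there is a number $c_g$ with the following property. If $(A,L)$ is a polarized abelian variety of dimension $g$, if $p\ge0$, and if
\[ \eps(A,L)\ >\ \max\{\,p+2,\ c_g\,\}, \]
then $L$ satisfies $(N_p)$.
\end{theoremalpha}

\noindent In every dimension and for all large $p$ there are examples with $\eps(A,L)=p+2$ for which $(N_p)$ fails. A term $c_g$ growing at least linearly in $g$ is also unavoidable (Remark \ref{sharp}). Our proof does not produce an explicit $c_g$, so for small $p$ it does not supersede the bound of \cite{LPP}.

The theorem comes from a more precise result, which says that in this range the only obstructions to $(N_p)$ are elliptic curves.

\begin{theoremalpha}\label{B}
Given $g$ and $\eta>0$, there is an integer $p_0(g,\eta)$ such that the following holds for $p\ge p_0$. Suppose that $\eps(A,L)\ge\eta p$, and that every irreducible curve $C\subseteq A$ with $L\cdot C<(1+\eta)p$ is elliptic. Then $L$ satisfies $(N_p)$ if and only if $A$ contains no elliptic curve $E$ with $L\cdot E\le p+2$.
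\end{theoremalpha}

The hypotheses can be checked on abelian subvarieties.

\begin{corollaryalpha}\label{C}
There is an integer $p_1(g)$ such that, for $p\ge p_1$, property $(N_p)$ holds provided that
\[ L\cdot E\ \ge\ p+3\qquad\text{and}\qquad L^b\cdot B\ \ge\ \big(\tfrac34\,p\big)^b \]
for all elliptic curves $E\subseteq A$ and all abelian subvarieties $B\subseteq A$ of dimension $b\ge2$.
\end{corollaryalpha}

Criteria of this shape originate with K\"uronya and Lozovanu \cite{KL}, who treated surfaces. Their bound was improved by Ito \cite{Ito1}, Rojas \cite{Rojas}, and most recently Li, Song and Wang \cite{LSW}, who obtain the equivalence in Theorem \ref{B} for surfaces with $p\ge1$ and $L^2>2(p+2)^2$. In terms of Seshadri constants this gives $(N_p)$ when $\eps(A,L)>\sqrt2\,(p+2)$. In higher dimension, Ito asked whether the inequalities $L^b\cdot B>(b(p+2))^b$ suffice. He proved this for threefolds \cite{Ito2}, and Jiang \cite{Jiang} proved a version with a larger constant in all dimensions. These higher-dimensional results use the theorem of Jiang--Pareschi \cite{JP} and Caucci \cite{Caucci} that $(N_p)$ holds when the basepoint-freeness threshold is less than $1/(p+2)$. That criterion cannot yield Theorem \ref{A}. For the $m$-th power of a very general principal polarization it applies only when $p\le m-3$, whereas the Seshadri constant is of order $mg$.

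Here is an outline of the proof. As in \cite{LPP}, we work on a product of copies of $A$ with coordinates $(x,y_1,y_2,\dots)$, and study the ideal of the locus where $x$ equals one of the $y_a$. Each point $y_a$ uses up some positivity in the variable $x$, and we can afford about $L/p$ per point. Rather than treating the points one by one, we treat them in blocks of a large fixed size. A block of \emph{distinct} points turns out to cost strictly less than its share, apart from contributions supported along elliptic curves, and those can be computed exactly. This rests on Nadel vanishing and Ramsey's theorem. Colliding points may cost more. However, syzygies involve only \emph{alternating} cohomology classes, and this allows us to place all but boundedly many points in blocks without collisions. The savings on the blocks pay for the points left over. The idea of passing from separation of points to syzygies on a Cartesian product is that of Ein, Lazarsfeld and Yang \cite{ELY}. The use of tensor products of $\QQ$-twisted sheaves follows Caucci.

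In \S1 we reduce Theorem \ref{B} to a statement about one block, which is proved in \S2 and \S3. The necessity of the condition on elliptic curves, the remaining deductions, and some examples are in \S4.

Throughout, curves are irreducible, and tensor products, pullbacks and pushforwards are derived. The class \emph{generated} by some objects $\cG$ of a bounded derived category consists of the direct summands of iterated extensions of the $\cG[i]$ with $i\ge0$. For rational numerical classes, $\xi\le\zeta$ means that $\zeta-\xi$ is nef. On an abelian variety of dimension $b$ we put $\chi(\xi)=\xi^b/b!$.

\section{Proof of Theorem B}

\subsection*{Twisted complexes}
We begin with some standard facts, in the form in which we need them. The first uses a resolution of the diagonal, as in \cite{Orlov}.

\begin{lemma}\label{diag}
Let $\Theta$ be an ample line bundle on an abelian variety $X$. There is an integer $r$ with the following property. If $\kappa\supseteq\CC$ is a field and $\cF\in D^b(X_\kappa)$ satisfies $H^{>0}(\cF\otimes\Theta^j)=0$ for all $j\ge e$, then $\cF$ lies in the class generated by the $\Theta^{-j}$ with $j\le e+r$.
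\end{lemma}

\begin{proof}
Resolve $\OO_\Delta$ by sums of bundles $\Theta^{-a_i}\boxtimes\Theta^{-a_i}$, and truncate at $i=2\dim X$. Since Ext groups of sheaves on $X\times X$ vanish in degrees above $2\dim X$, the sheaf $\OO_\Delta$ is a direct summand of the truncated complex. Put $a=\max a_i$, and apply the corresponding integral transform to $\cF\otimes\Theta^{e+a}$. This gives the assertion with $r=2a$.
\end{proof}

Write $m$ also for multiplication by $m$ on $X$. Given $\cF\in D^b(X)$ and a rational class $\xi$, we say that $\cF\tw\xi$ is \emph{GV} if
\[ H^{>0}(X,\,m^*\cF\otimes\cL)=0 \]
for all $m\ge1$ and all line bundles $\cL$ with $\cL-m^2\xi$ ample (compare \cite{Hacon, PP, JP}). Such an $\cF$ lies in $D^{\le0}$, and $H^{>0}(\cF)=0$ if $-\xi$ is ample. The condition passes to generated classes, to larger $\xi$, and to limits in $\xi$. As $\OO_X$ is a summand of $m_*\OO_X$, it need only be tested for sufficiently divisible $m$. For instance $(m_*\cL)\tw{-\cL/m^2}$ is GV, because $m^*m_*\cL$ is a sum of translates of $\cL$.

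\begin{lemma}\label{GV}
\textup{(i)} If $\cF\tw\xi$ and $\cG\tw\zeta$ are GV, so are $(\cF\otimes\cG)\tw{\xi+\zeta}$ and the pullback of $\cF\tw\xi$ by any homomorphism.

\textup{(ii)} Let $f:X'\to X$ be a homomorphism. If $\cG\tw\zeta$ is GV and $f^*(\xi+\lambda)-\zeta$ is ample for every ample $\lambda$, then $(f_*\cG)\tw\xi$ is GV.

\textup{(iii)} Let $W$ be smooth and projective, and let $\mu:W\to X$ be generically finite onto its image. Let $P$ be a line bundle and $D$ an effective $\QQ$-divisor on $W$ with $P+\mu^*\xi-D$ nef. Then $\mu_*(\omega_W\otimes P\otimes\JJ(D))\tw\xi$ is GV.

\textup{(iv)} If $\JJ$ is a nonzero ideal sheaf with $\JJ\tw\xi$ GV, and $F$ is the exceptional divisor of its blow-up, then $\xi-F$ is nef.
\end{lemma}

\begin{proof}
By Lemma \ref{diag}, $\cF\tw\xi$ is GV if and only if, for every ample $\lambda$ and all sufficiently divisible $m$, the object $m^*\cF$ lies in the class generated by the line bundles $P$ with $P+m^2(\xi+\lambda)$ ample. This gives (i). Then (ii) follows from
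\[ H^i(m^*f_*\cG\otimes\cL)=H^i(\cG\otimes f^*m_*\cL). \]
Part (iii) is Nadel vanishing on the \'etale covers of $W$ induced by $m$. For (iv), take $\Theta$ very ample and $\cL\equiv m^2\xi$. By Castelnuovo--Mumford regularity, $m^*\JJ\otimes\cL\otimes\Theta^{\dim X+1}$ is globally generated. So $\xi+(\dim X+1)\Theta/m^2-F$ is nef, and we let $m\to\infty$.
\end{proof}

Let $H$ be an ample rational class on $A$, and $Z\subset A$ a finite set. If $\sigma H-\sum F_z$ is ample on the blow-up of $Z$, where the $F_z$ are the exceptional divisors, then Bertini's theorem gives $D\equiv g\sigma H$ with $\JJ(D)=\II_Z$, as in \cite[Lemma 1.2]{LPP}. Passing to the limit,
\begin{equation}\label{points}
\sigma H-\textstyle\sum F_z\ \text{ nef}\quad\Longrightarrow\quad\II_Z\tw{g\sigma H}\ \text{ is GV}.
\end{equation}
In particular $\II_x\tw{tH}$ is GV for all $x\in A$ and $t\ge g/\eps(A,H)$.

\subsection*{Reduction to exterior powers of bounded order}
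Now let $(A,L)$ satisfy the hypotheses of Theorem \ref{B} and contain no elliptic curve of degree $\le p+2$. Put $n=p+\frac32$. After shrinking $\eta$ we may assume, for $p$ large, that $\eta\le1$ is rational, that $\eps(A,L)\ge\eta n$, and that all curves of degree $<(1+\eta)n$ are elliptic. A \emph{constant} will mean a number depending only on $g$ and $\eta$.

For $p$ large $L$ is very ample, by \cite{LPP}. Let $M$ be the kernel of the evaluation map $H^0(L)\otimes\OO_A\to L$. It is well known (see e.g.\ \cite[Proposition 2.1]{LSW}) that $(N_p)$ holds if
\begin{equation}\label{criterion}
H^1(A,\Lambda^iM\otimes L^h)=0\qquad\text{for }1\le i\le p+1,\ h\ge1.
\end{equation}

\begin{proposition}\label{wedge}
There is a constant $K_0$ such that, if $K\ge K_0$ and $n$ is large in terms of $g,\eta,K$, then $(\Lambda^KM)\tw{\frac KnL}$ is GV.
\end{proposition}

This implies \eqref{criterion}. Indeed, take $n$ large enough for all $K\in[K_0,2K_0)$. Every $i\ge K_0$ is a sum of such integers $K$, and $\Lambda^iM$ is a summand of the tensor product of the corresponding $\Lambda^KM$. So $(\Lambda^iM)\tw{\frac inL}$ is GV, and $i/n<1$ for $i\le p+1$. For $i<K_0$, note that the pullback of $L$ by the difference map is $\le2(L\boxtimes L)$. Hence $M\tw{\frac{2g}{\eta n}L}$ is GV by \eqref{points} and Lemma \ref{GV}, and this suffices once $n>2gK_0/\eta$.

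\subsection*{An auxiliary polarization}
It will be useful to replace $L/n$ by a smaller class of bounded volume. Let $H$ be an ample rational class and $B\subseteq A$ an abelian subvariety. The orthogonal complement of $B$ is isogenous to $A/B$, so $H$ induces an ample rational class $H_{A/B}$ on $A/B$. We use the same symbol for its pullback to $A$. Then
\[ H_{A/B}\le H\qquad\text{and}\qquad\chi(H)=\chi(H|_B)\,\chi(H_{A/B}). \]
Ohta \cite[Theorem 1.2]{Ohta}, building on Nakamaye \cite{Nak}, showed that if $\eps(A,H)<\frac1g(H^g)^{1/g}$, then $\eps(A,H)=\eps(B,H|_B)$ for a proper abelian subvariety $B$. By induction there is always an abelian subvariety $B$, of some dimension $b\ge1$, with
\begin{equation}\label{ohta}
(H^b\cdot B)^{1/b}\ \le\ b\cdot\eps(A,H).
\end{equation}

Suppose that $\eps(A,H)\ge\eta$, so that $\chi(H|_{B'})\ge\eta^g/g!$ for all $B'$. If $\chi(H|_B)$ is at most a constant, then \eqref{ohta} on $A/B$ bounds $\eps(A/B,H_{A/B})$ below by a positive constant. Therefore
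\begin{equation}\label{IB}
\II_B\tw{c\,H_{A/B}}\ \text{ is GV for some constant }c.
\end{equation}

\begin{lemma}\label{shrink}
There is an ample rational class $H\le L/n$ such that $\eps(A,H)\ge\eta$, $\chi(H)\le(3g)^g$, and every curve with $H\cdot C<1+\eta$ is elliptic.
\end{lemma}

\begin{proof}
Start with $H=L/n$ and $B=0$, and repeat the following step until $B=A$. If $\eps(A/B,H_{A/B})>3$, replace $H$ by $H-(1-t)H_{A/B}$, with $0<t<1$ chosen to bring this Seshadri constant into $[2,3]$. Curves in cosets of $B$ keep their degree. Any other curve has new degree at least $2\mult_xC$ for every $x$, as one sees by projecting to $A/B$. So the first and third properties persist. Now \eqref{ohta} gives $B'\supsetneq B$ with $\chi(H|_{B'})\le(3g)^{\dim B'/B}\chi(H|_B)$, and we replace $B$ by $B'$.
\end{proof}

We fix this class $H$ until the end of \S3. An elliptic curve $E$ through the origin is \emph{short} if $H\cdot E<1+\eta$.

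\subsection*{Blocks}
For a finite set $S$, let $X_S=A\times A^S$, with coordinates $x$ and $y_a$ $(a\in S)$. Pullbacks from the factors are indicated by subscripts, and $H_S=\sum_aH_a$. Let $\delta_a=x-y_a:X_S\to A$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\tfrac1{s+t}\,\delta_a^*\xi\ \le\ \tfrac1s\,\xi_x+\tfrac1t\,\xi_a\qquad(\xi\text{ nef},\ s,t>0).
\end{equation}
Let $\II_{ab}$ be the ideal of $\{y_a=y_b\}$, and put
\[ \II_S=\bigotimes_{a\in S}\delta_a^*\II_0,\qquad\fd_S=\bigotimes_{\{a,b\}\subseteq S}\II_{ab}. \]
Here and below, $\{a,b\}$ runs over two-element subsets. Thus $\II_S$ is the ideal of $\Sigma=\bigcup_a\{x=y_a\}$, while $\fd_S$ is a complex with a natural map to $\OO$. Objects on $X_T$ with $T\subseteq S$ are pulled back to $X_S$ without comment.

A quantity is \emph{bounded} if it is bounded in terms of $g$, $\eta$ and $|S|$. We say that $\cG\in D^b(X_S)$ has \emph{cost $t$} if
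\[ \cG\tw{tH_x+\ell H_S}\ \text{ is GV for some bounded }\ell. \]
So each assertion about cost includes the assertion that $\ell$ can be chosen independently of $(A,H)$. Costs add under tensor product. By \eqref{points} and \eqref{CS}, $\delta_a^*\II_0$ has cost $2g/\eta$ and $\II_{ab}$ has cost $0$.

Write $\II_{0/B}$ for the ideal of the origin in an abelian subvariety $B$, viewed as a sheaf on $A$. An object of $D^b(X_S)$ is \emph{elliptic} if it has the form
\begin{equation}\label{elliptic}
\cG\otimes\bigotimes_{a\in T}\delta_a^*\II_{0/B_a},
\end{equation}
where $T\subseteq S$, the object $\cG$ has cost $|S|-|T|$, each $B_a$ is either $A$ or a short elliptic curve, and at least one $B_a$ is a short elliptic curve. Let $\cC_S(t)$ be the class of objects of cost $t$. Let $\cP_S(t)$ be the class generated by $\cC_S(t)$ and the elliptic objects. Both classes are stable under tensoring with objects of cost $0$. If $S=S_1\sqcup\dots\sqcup S_q\sqcup R$, then one checks on generators that
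\begin{equation}\label{product}
\II_R\otimes\bigotimes_{i=1}^q\cP_{S_i}\big(|S_i|-1\big)\ \subseteq\ \cP_S\big(|S|-q+\tfrac{2g}\eta|R|\big).
\end{equation}

The next statement expresses the saving on a block of distinct points. Its proof occupies the following two sections.

\begin{proposition}\label{block}
There are constants $k$ and $N$ such that, for $|S|=k$, the natural map $\fd_S^{\otimes N}\otimes\II_S\to\II_S$ factors through an object of $\cP_S(k-1)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{wedge}]
Let $S=\{1,\dots,K\}$. Take $\cB=m_*\cL$ with $\cL-m^2\frac KnL$ ample, and for $\cG\in D^b(X_S)$ put
\[ \Phi^i(\cG)=H^i\Big(X_S,\ \cG\otimes\cB_x\otimes\bigotimes_{a\in S}L_a\Big). \]
By the K\"unneth formula $\Phi^i(\II_S)=H^i(A,M^{\otimes K}\otimes\cB)$. We must show that the alternating part of this group vanishes for $i>0$.

\smallskip\noindent\emph{Step 1: for $n$ large, $\Phi^{>0}$ vanishes on $\cP_S(K)$.}
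Since $H\le L/n$, it is enough to show that each generator becomes GV after twisting by
\begin{equation}\label{twist}
\tfrac KnL_x+\tfrac23L_S+\ell H_S
\end{equation}
with $\ell$ bounded. This is clear for objects of cost $K$. Consider an object \eqref{elliptic}, and choose $a_0\in T$ such that $E=B_{a_0}$ is short. Every elliptic curve $E'$ has $L\cdot E'\ge p+3=n+\frac32$, so $\II_{0/E'}\tw{L/(n+\frac32)}$ is GV. As $\II_0$ is an extension of $\II_{0/E}$ by $\II_E$, it follows from \eqref{IB} that
\[ \II_{0/B_a}\tw\xi\ \text{ is GV for all }a\in T,\qquad\text{where }\ \xi=\frac{L}{n+\frac32}+cH_{A/E}. \]
By \eqref{CS},
\[ \delta_a^*\xi\ \le\ \tfrac1nL_x+\tfrac23L_a+2c\,(H_{A/E})_x+2c\,H_a. \]
It remains to remove the terms $(H_{A/E})_x$. The factor $\delta_{a_0}^*\II_{0/E}$ is a sheaf on the abelian subvariety $\{x-y_{a_0}\in E\}$, on which the class $(H_{A/E})_{a_0}-(H_{A/E})_x$ vanishes. By Lemma \ref{GV}(i) and (ii), we may add any multiple of this class to the twist of that factor. Adding $2c|T|$ times it gives \eqref{twist}.

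\smallskip\noindent\emph{Step 2: for $n$ large, $\Phi^{\ge2}(\II_S\otimes\cN)=0$ if $\cN$ has cost $0$.}
The sheaf $\OO_\Sigma$ is filtered with quotients $\II_{\{1,\dots,a-1\}}\otimes\OO_{\{x=y_a\}}$. These have cost $0$, since $\OO_{\{x=y_a\}}\tw{t(H_a-H_x)}$ is GV for every $t$. Hence $\II_S[1]$ has cost $0$, and Step 1 applies.

\smallskip\noindent\emph{Step 3: alternating classes come from blocks of distinct points.}
Cut $S$ into consecutive blocks of length $k$, the last possibly shorter. Let $\cN_j$ be the tensor product of the $\II_{ab}^{\otimes N}$ over all $a<b\le j$ lying in a common block. Let
\[ V_j\ \subseteq\ \Phi^1(\II_S\otimes\cN_j) \]
be the subspace of classes that are alternating in the last $u=K-j$ variables. We claim that there is a constant $u_0$ such that, for $u>u_0$, the natural map followed by antisymmetrization is a surjection $V_{j+1}\to V_j$.

Let $T$ be the set of indices $a\le j$ in the block of $j+1$, so that $|T|<k$. For $i>j$ put $\fa_i=\bigotimes_{a\in T}\II_{ai}^{\otimes N}$, and let $Q_i$ be the cone of $\fa_i\to\OO$. We represent all the $\fa_i$ by pullbacks of a single complex of vector bundles. Then $\cQ=\bigotimes_{i>j}Q_i$ and the map $\OO\to\cQ$ are equivariant for permutations of the last $u$ variables.

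We first show that the alternating part of $\Phi^1(\II_S\otimes\cN_j\otimes\cQ)$ is zero. Pushing forward to $X_T$ identifies it with
\[ H^1(X_T,\ \cF\otimes\Lambda^u\cE). \]
Here $\cE$ is the pushforward of $\delta_i^*\II_0\otimes Q_i\otimes L_i$ along one variable $y_i$, and $\Lambda^u\cE$ is the alternating summand of $\cE^{\otimes u}$. The object $\cF$ is the pushforward to $X_T$ of the remaining factors, which involve only $x,y_1,\dots,y_j$. It lies in $D^{\le0}$ for $n$ large, by Lemma \ref{GV}(ii) applied to the completed blocks.

Over a point $(x,y)\in X_T$, the complex $Q_i$ restricts to an object of $D^{\le0}(A)$ with finite support. So the derived fibre of $\cE$ at $(x,y)$ lies in degrees $\le0$, and its cohomology in degree $0$ has dimension
\[ \operatorname{length}\Big(\II_x\Big/\,\II_x\cdot\prod_{a\in T}\II_{y_a}^N\Big). \]
This is at most a constant $v$. Exterior powers of the degree $0$ part vanish beyond the $v$-th, so all derived fibres of $\Lambda^u\cE$ lie in degrees $\le v-u$. By Nakayama's lemma, $\Lambda^u\cE\in D^{\le v-u}$. Since $\dim X_T\le gk$, the required vanishing holds for $u>u_0=v+gk$.

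Now $\cQ$ has a filtration $\OO=F_0\subset F_1\subset\dots\subset F_u=\cQ$ with
\[ F_s/F_{s-1}=\bigoplus_{j<i_1<\dots<i_s}\fa_{i_1}\otimes\dots\otimes\fa_{i_s}[s]. \]
By Step 2, $\Phi^0(\II_S\otimes\cN_j\otimes F_s/F_{s-1})=0$ for $s\ge2$. So a class in $V_j$, which dies in $\Phi^1(\II_S\otimes\cN_j\otimes\cQ)$, already dies in $\Phi^1(\II_S\otimes\cN_j\otimes F_1)$. It is therefore a sum of classes coming from the groups $\Phi^1(\II_S\otimes\cN_j\otimes\fa_i)$, $i>j$. These groups are permuted transitively, and $\cN_j\otimes\fa_{j+1}=\cN_{j+1}$. Antisymmetrizing proves the claim.

\smallskip\noindent\emph{Step 4.}
Let $qk$ be the largest multiple of $k$ with $K-qk\ge u_0$. By Step 3, every class in $V_0$ is the antisymmetrization of a class in the image of
\begin{equation}\label{last}
\Phi^1(\II_S\otimes\cN_{qk})\lra\Phi^1(\II_S).
\end{equation}
Choose $K_0$ so that $K\ge K_0$ implies $q\ge\frac{2g}\eta(u_0+k)$. By Proposition \ref{block} and \eqref{product}, the map $\II_S\otimes\cN_{qk}\to\II_S$ factors through $\cP_S(K)$. So \eqref{last} is zero by Step 1, and $V_0=0$. The groups $\Phi^{\ge2}(\II_S)$ vanish by Step 2.
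\end{proof}

\section{Proof of Proposition \ref{block}}

We need a way to assemble factorizations. Let $\cP$ denote either $\cC_S(t)$ or $\cP_S(t)$, and let $\fa$ be a tensor product of ideals of cost $0$. A morphism $\cG'\to\cG$ \emph{factors through $\cP$ up to $\fa$} if the induced map $\fa^{\otimes N}\otimes\cG'\to\cG$ factors through an object of $\cP$ for some bounded $N$. An object \emph{lies in $\cP$ up to $\fa$} if its identity morphism has this property. This holds trivially for every shift of a sheaf $\cG$ annihilated by one of the factors of $\fa$, because then $\fa\otimes\cG\to\cG$ is zero. The following is a variant of the ghost lemma (compare \cite{Chr}).

\begin{lemma}\label{ghost}
\textup{(i)} Let $\cG'\xrightarrow{f}\cG\to\cG''$ be a triangle. If $f$ factors through $\cP$ up to $\fa$, and $\cG''$ lies in $\cP$ up to $\fa$, then $\cG$ lies in $\cP$ up to $\fa$. In particular, lying in $\cP$ up to $\fa$ is preserved by extensions.

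\textup{(ii)} Let $\II$ be an ideal of cost $0$. If $\cG$ lies in $\cP$ up to $\fa\otimes\II$, and $\cG\otimes\OO/\II$ lies in $\cP$ up to $\fa$, then $\cG$ lies in $\cP$ up to $\fa$.
\end{lemma}

\begin{proof}
(i) After replacing $\fa$ by a power, we have factorizations $\fa\otimes\cG'\to P'\to\cG$ and $\fa\otimes\cG''\to P''\to\cG''$ with $P',P''\in\cP$. Let $\cG_1$ be the homotopy pullback of $\cG\to\cG''\leftarrow P''$. It is an extension of $P''$ by $\cG'$, and $\fa\otimes\cG\to\cG$ lifts to $\cG_1$. The map $\fa\otimes\cG_1\to\cG$ in turn factors through the homotopy pushout of $P'\leftarrow\fa\otimes\cG'\to\fa\otimes\cG_1$. This pushout is an extension of $\fa\otimes P''$ by $P'$, so it lies in $\cP$. Thus $\fa^{\otimes2}\otimes\cG\to\cG$ factors through $\cP$.

(ii) Apply (i) to $\II^{\otimes N}\otimes\cG\to\cG$, whose cone is an iterated extension of the objects $\II^{\otimes i}\otimes\cG\otimes\OO/\II$ with $i<N$.
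\end{proof}

Let $A_0\subseteq A$ be the abelian subvariety generated by the curves through $0$ with $H\cdot C\le2g^2$. It contains the short elliptic curves, and every curve of degree at most $2g^2$ lies in a coset of $A_0$.

\begin{lemma}\label{A0}
There are a very ample line bundle $\Theta$ on $A_0$ and an integer constant $c$ such that
\[ \chi(H|_{A_0})\le c\qquad\text{and}\qquad c^{-1}\Theta\le H|_{A_0}\le c\,\Theta. \]
The number of short elliptic curves is at most a constant.
\end{lemma}

\begin{proof}
Write $A_0=\CC^b/\Gamma$. At most $g$ of the curves in question generate $A_0$. Let $\gamma\in\Lambda^2\Gamma$ be the sum of their homology classes. In suitable complex coordinates $s_i+\sqrt{-1}\,t_i$ we have
\[ H|_{A_0}=\sum ds_i\wedge dt_i,\qquad\gamma=\sum\gamma_i\,\partial_{s_i}\wedge\partial_{t_i}, \]
and $\gamma_i>0$ because the curves generate. If $P\ge1$ is the Pfaffian of $\gamma$ with respect to $\Gamma$, then
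\begin{equation}\label{pfaffian}
\sum\gamma_i=H\cdot\gamma,\qquad\prod\gamma_i=P\cdot\chi(H|_{A_0}).
\end{equation}
Now $H\cdot\gamma\le2g^3$ and $\chi(H|_{A_0})\ge\eta^g/g!$. So $P$, $\chi(H|_{A_0})$ and all the $\gamma_i^{\pm1}$ are at most a constant. The positive form $P\sum\gamma_i^{-1}ds_i\wedge dt_i$ is integral, and we take for $\Theta$ three times this polarization.

For a short $E$, the orthogonal projection onto its tangent space with respect to $\Theta$, multiplied by $\Theta\cdot E$, is a self-adjoint endomorphism of $\Gamma$. The Hilbert--Schmidt norms of these endomorphisms are at most a constant, and by integrality their mutual distances are at least $1$. This bounds their number.
\end{proof}

Let $\mathbf B$ be the set consisting of $0$, $A_0$ and the short elliptic curves. For $B\in\mathbf B$ let $\II^B_{ab}$ be the ideal of $\{y_a-y_b\in B\}$. It has cost $0$ by \eqref{IB}, and so does $\OO/\II_{ab}^B$. Put
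\[ \fd_S^B=\bigotimes_{\{a,b\}\subseteq S}\II_{ab}^B,\qquad\fe_S=\fd_S\otimes\bigotimes_{E\text{ short}}\fd_S^E. \]
In the next three statements, $k=|S|$ is any integer larger than a suitable constant. We first consider points in distinct cosets of $A_0$.

\begin{lemma}\label{free}
$\II_S$ lies in $\cC_S(k-1)$ up to $\fd_S^{A_0}$.
\end{lemma}

\begin{proof}
\emph{Step 1: multiplicities of curves.} We claim that a curve $C$ of degree $d=H\cdot C$ satisfies
\begin{equation}\label{mult}
\sum_{z\in C}(\mult_zC-1)^2\ \le\ 2d^2/\eta^2.
\end{equation}
Let $\tilde C$ be the normalization and $f:\tilde C\times\tilde C\to A$ the difference map. Then $\II_0$ generates an ideal $\OO(-\Delta)\cdot\mathfrak q$, with $\mathfrak q$ of finite colength. Suppose that the branches of $C$ at $z$ have multiplicities $e_i$. The Samuel multiplicity of $\mathfrak q$ is at least $e_ie_j$ at the point given by two branches $i\ne j$, and at least $(e_i-1)^2$ at the point given by $(i,i)$. These numbers sum to at least $(\mult_zC-1)^2$.

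Put $G=f^*H/\eta$. Since $\eps(A,H)\ge\eta$, the class $G-\Delta-F$ is nef on the blow-up of $\mathfrak q$, where $F$ is the exceptional divisor. So $G-\Delta$ is nef, and
\[ e(\mathfrak q)\ \le\ (G-\Delta)^2\ \le\ G^2\ \le\ 2d^2/\eta^2, \]
the last inequality being the Hodge index theorem. This proves \eqref{mult}.

Let $U\subseteq A^S$ be the open set where the $y_a$ are distinct modulo $A_0$. We may assume $U\neq\emptyset$. For $y\in U$ put $Z=\{y_a\}$. If $d\le2g^2$, then $C$ contains at most one point of $Z$. In any case \eqref{mult} gives $\sum_{z\in Z}\mult_zC\le k+\sqrt{2k}\,d/\eta$. So the hypothesis of \eqref{points} holds with
\[ \sigma=\Big\lceil\frac k{2g^2}+\frac{\sqrt{2k}}\eta\Big\rceil. \]
Let $t$ be the least integer exceeding $g\sigma+g/\eta$. Then $gt\le k-1$ for $k$ large.

\smallskip\noindent\emph{Step 2: a multiplier ideal.} Choose $\cL\equiv m^2tH$ and put $\cB=m_*\cL$. This is a vector bundle of rank $\rho=m^{2g}$ with $c_1(\cB)\equiv\rho tH$. By \eqref{points} and Lemma \ref{GV}(i), $H^1(\cB\otimes\II_Z\otimes\II_x)=0$ for all $x\in A$ and $y\in U$. The object $\II_Z\otimes\II_x$ differs from the product ideal only on a finite set, so also
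\[ H^1(A,\ \cB\otimes(\II_Z\cdot\II_x))=0. \]
Consider the evaluation map
\[ H^0(\cB)\otimes\OO_{X_S}\lra\cB_x\oplus\bigoplus_{a\in S}\cB_a \]
and its ideal $\mathfrak f$ of maximal minors. Over $A\times U$ the map is surjective away from $\Sigma$. Near a point of $A\times U$ with $x=y_a$, trivialize $\cB$ and subtract the component $\cB_a$ from the component $\cB_x$. By Nakayama's lemma the image is then $\II_S^{\oplus\rho}\oplus\OO^{\oplus k\rho}$. Hence $\mathfrak f=\II_S^{\,\rho}$ on $A\times U$.

The multiplier ideal $\JJ=\JJ(\mathfrak f^{g/\rho})$ therefore equals $\II_S$ on $A\times U$, and so is contained in $\II_S$. The ideal $\mathfrak f$ is generated by sections of a line bundle of class $\rho t(H_x+H_S)$. By Lemma \ref{GV}(iii), $\JJ\tw\xi$ is GV for $\xi=gt(H_x+H_S)$. In particular $\JJ$ has cost $k-1$.

\smallskip\noindent\emph{Step 3: a Nullstellensatz bound.} We use the argument of \cite{EL, CEL}. Let $F=\sum r_iF_i$ be the exceptional divisor of the normalized blow-up of $\JJ$. Let $Z_i\subset X_S$ be the image of $F_i$, and put $h=\dim X_S$. As $\xi-F$ is nef by Lemma \ref{GV}(iv), and $-F$ is relatively ample,
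\[ \xi^h\ \ge\ \xi^h-(\xi-F)^h\ =\ \sum_jF\cdot\xi^j\cdot(\xi-F)^{h-1-j}\ \ge\ r_i\,(\xi^{\dim Z_i}\cdot Z_i). \]
Since $\eps(X_S,\xi)\ge gt\eta\ge1$, we get $r_i\le N:=\lceil\xi^h\rceil$. This number is bounded, by Lemma \ref{shrink}.

Let $\mathfrak b$ be the ordinary product of the ideals $\II_{ab}^{A_0}$. If $Z_i$ meets $A\times U$, then $\II_S$ vanishes to order $r_i$ along $F_i$. Otherwise $\mathfrak b$ vanishes along $F_i$. Multiplier ideals are integrally closed, so $\mathfrak b^N\II_S\subseteq\JJ\subseteq\II_S$. This is the required factorization.
\end{proof}

Next we consider points in a single coset. For an abelian subvariety $B$, define abelian subvarieties $X_B\subseteq Y_B\subseteq X_S$ by
\[ X_B=\{x-y_a\in B\text{ for all }a\},\qquad Y_B=\{y_a-y_b\in B\text{ for all }a,b\}, \]
and put $\cK_S^B=\bigotimes_{a\in S}\delta_a^*\II_{0/B}$.

\begin{lemma}\label{coset}
Let $B\in\mathbf B$. If $\cK_S^B$ lies in $\cP_S(k-1)$ up to $\fa$, then $\II_S\otimes\OO_{Y_B}$ lies in $\cP_S(k-1)$ up to $\fa\otimes\fd_S$.
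\end{lemma}

\begin{proof}
Represent $\cK_S^B$ by the product of the complexes $\delta_a^*[\OO_B\to\OO_0]$. Its term in degree $i$ is the sum of the structure sheaves of the loci in $X_B$ where $x$ equals $i$ given points $y_a$. For $i\ge2$ each of these sheaves is annihilated by a factor of $\fd_S$. By Lemma \ref{ghost}(i) we may thus replace $\cK_S^B$ by the two-term complex
\[ \cF^B=\Big[\,\OO_{X_B}\lra\bigoplus_a\OO_{X_B\cap\{x=y_a\}}\Big], \]
and likewise $\II_S=\cK_S^A$ by $\cF^A$. The terms of $\cF^A$ are flat over $A^S$, and $Y_B\cap\{x=y_a\}=X_B\cap\{x=y_a\}$. So there is a triangle
\[ \II_{X_B/Y_B}\lra\cF^A\otimes\OO_{Y_B}\lra\cF^B. \]
Its first term is $\delta_a^*\II_B\otimes\OO_{Y_B}$ for any $a$. By \eqref{IB} this has constant cost, hence cost $k-1$ for $k$ large.
\end{proof}

If $E$ is short, then $\cK_S^E$ is an elliptic object, so Lemma \ref{coset} applies to it. For $A_0$ we use the following result, proved in \S3.

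\begin{proposition}\label{inside}
$\cK_S^{A_0}$ lies in $\cC_S(k-1)$ up to $\fe_S$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{block}]
Fix a constant $k_1$ such that the last three statements hold for sets of size $k_1$. Let $|S|=k$ be a much larger constant, to be specified. Let $\Omega$ be the set of pairs $\omega=(B,\{a,b\})$ with $B\in\mathbf B$ and $\{a,b\}\subseteq S$, and write $\II_\omega=\II_{ab}^B$. The size of $\Omega$ is bounded. We show by descending induction on $\Pi\subseteq\Omega$ that
\[ \cG_\Pi=\II_S\otimes\bigotimes_{\omega\in\Pi}\OO/\II_\omega \]
lies in $\cP_S(k-1)$ up to $\fd_S$. The case $\Pi=\emptyset$ is the proposition.

If $\Pi$ contains some $(0,\{a,b\})$, then $\fd_S\otimes\cG_\Pi\to\cG_\Pi$ is zero. Assume that it does not. It is enough to show that
\begin{equation}\label{stratum}
\cG_\Pi\ \text{ lies in }\cP_S(k-1)\text{ up to }\bigotimes_{\omega\notin\Pi}\II_\omega,
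\end{equation}
since Lemma \ref{ghost}(ii) and the inductive hypothesis then remove the factors with $B\ne0$ one at a time.

Colour the pairs $\{a,b\}$ as follows. If $(E,\{a,b\})\in\Pi$ for some short $E$, use one such $E$ as the colour. Failing that, use the colour $A_0$ if $(A_0,\{a,b\})\in\Pi$. Colour the remaining pairs white. The number of colours is at most a constant. By Ramsey's theorem, $S$ is a disjoint union of monochromatic sets $T$ of size $k_1$ and a remainder $R$, where $|R|$ is at most a constant independent of $k$.

To a white set $T$ we apply Lemma \ref{free}. If $T$ has colour $B$, fix $a\in T$. The product of the factors $\OO/\II_{ab}^B$ of $\cG_\Pi$, for $b\in T\setminus\{a\}$, is the sheaf $\OO_{Y_B}$ on $X_T$. So we can apply Lemma \ref{coset}, together with Proposition \ref{inside} if $B$ is not short. In all three cases the ideals used are of the form $\II_\omega$ with $\omega\notin\Pi$. The other factors $\OO/\II_\omega$ of $\cG_\Pi$ have cost $0$. Hence \eqref{stratum} follows from \eqref{product}, as soon as $k$ is so large that there are at least $1+\frac{2g}\eta|R|$ sets $T$.
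\end{proof}

\section{Proof of Proposition \ref{inside}}

Put $B=A_0$, which we may assume nonzero. Form $\II_S$ and $\fe_S$ on $B\times B^S$, and measure cost there with $H|_B$. It suffices to prove that
\begin{equation}\label{onB}
\II_S\ \text{ lies in }\cC_S(k-2)\text{ up to }\fe_S\quad\text{on }B\times B^S.
\end{equation}
To see this, fix an index $1\in S$ and consider the homomorphism
\[ \pi:X_B\lra B\times B^S,\qquad(x,y)\mapsto\big(x-y_1,\,(y_a-y_1)_a\big). \]
Then $\cK_S^B$ is the pushforward of $\pi^*\II_S$ to $X_S$. The restriction to $X_B$ of the map $\fe_S\to\OO_{X_S}$ factors through $\pi^*\fe_S$, as one checks for each ideal separately. Finally, by \eqref{CS} and Lemma \ref{GV}, pulling back by $\pi$ and pushing forward to $X_S$ turns cost $k-2$ into cost $k-1$.

We now work on $B\times B^S$. Call algebraic data (varieties, sheaves, complexes, morphisms) \emph{bounded} if, as $(A,H)$ varies, they occur among the fibres of a single family over a base of finite type. An algebraic construction with constructible hypotheses can be made to yield bounded output from bounded input: one performs it at the geometric generic points of the base, spreads out, and uses Noetherian induction. In particular, all degrees and twists occurring in it are bounded. By Lemma \ref{A0}, the pair $(B,\Theta)$ and the short elliptic curves are bounded. So the integer $r$ of Lemma \ref{diag} can be taken to be a constant. The class $H$ is \emph{not} bounded data, as it may have large denominators. It enters the constructions below at just one point, where we check boundedness directly.

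Let $\OO(1)=\bigotimes_a\Theta_a$ on $B^S$.

\begin{lemma}\label{generic}
Let $Y\subseteq B^S$ be a bounded integral subvariety, not contained in any locus $\{y_a-y_b\in B'\}$ with $B'$ zero or a short elliptic curve. Then there is a nonzero section $s$ of $\OO_Y(j)$, with $j$ bounded, such that
\[ s:\ \II_S\otimes\OO_Y(-j)\lra\II_S\otimes\OO_Y \]
factors through an object of cost $k-2$.
\end{lemma}

Assuming the lemma, we show that $\II_S\otimes\cN$ lies in $\cC_S(k-2)$ up to $\fe_S$ for every bounded coherent sheaf $\cN$ on $B^S$. The case $\cN=\OO$ is \eqref{onB}. We use induction on the dimension of the support. The sheaf $\cN$ has a filtration whose quotients are twists of sheaves $\OO_Y$ with $Y$ integral, so by Lemma \ref{ghost}(i) we may take $\cN=\OO_Y$. If $Y$ lies in one of the excluded loci, then a factor of $\fe_S$ annihilates $\OO_Y$. Otherwise we apply Lemma \ref{ghost}(i) to the map $s$, whose cone $\II_S\otimes\OO_{Y\cap\{s=0\}}$ is covered by the induction.

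\begin{proof}[Proof of Lemma \ref{generic}]
Let $\kappa=\CC(Y)$. The $y_a$ give $k$ distinct rational points of $B_\kappa$, which we embed by $\Theta$. For $T\subseteq S$, let $Z_T$ be the corresponding set of points. With $c$ as in Lemma \ref{A0}, choose integer constants $e,k',d,k''$, in this order, such that
\begin{gather*}
k'=c(e+r)+1\le\binom{e+2}2,\qquad d\ge e^g\deg B,\\
k''-1\ \ge\ \max\Big\{c(d+r),\ \frac{k''+3d^2}{1+\eta}\Big\}.
\end{gather*}

\smallskip\noindent\emph{Step 1: partitioning the points.} We claim that every $S'\subseteq S$ with at least $d^2+dk''$ elements contains a subset $T$ of one of two kinds:
\begin{enumerate}
\item[(a)] $|T|=k'$, and $Z_T$ imposes independent conditions on forms of degree $e$;
\item[(b)] $|T|=k''$, and $Z_T$ lies in the smooth locus of a geometrically integral curve $C\subseteq B_\kappa$ of degree at most $d$.
\end{enumerate}
Suppose there is no subset of kind (a). Then $Z_{S'}$ imposes fewer than $\binom{e+2}2$ conditions on forms of degree $e$. So does the reduced locus $V\subseteq B_{\bar\kappa}$ cut out by the forms of degree $e$ through $Z_{S'}$. A surface imposes at least $\binom{e+2}2$ conditions, so $\dim V\le1$. By B\'ezout's theorem the degrees of the components of $V$ sum to at most $d$. Hence $V$ has at most $d^2$ singular or isolated points, and some curve $C\subseteq V$ contains $k''$ points of $Z_{S'}$ that are smooth on $V$. Since these points are rational, $C$ is defined over $\kappa$. This proves the claim.

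Thus $S$ is a disjoint union of sets $T$ of kinds (a) and (b), and a remainder with fewer than $d^2+dk''$ elements.

\smallskip\noindent\emph{Step 2: the generic fibre.} Fix one such $T$. Call an object of $D^b(B\times Y)$ \emph{cheap} if its pushforward to $B\times B^S$ has cost $|T|-1$. We claim that $\II_{Z_T}$ lies in the class generated by the generic fibres of bounded cheap objects.

The bundle $\Theta^{-i}\boxtimes\OO_Y$ is cheap whenever $ci\le|T|-1$, because a bounded sheaf on $B^S$ has cost $0$ by Lemma \ref{diag}. In case (a) we have $H^{>0}(\II_{Z_T}\otimes\Theta^i)=0$ for $i\ge e$, and the claim follows from Lemma \ref{diag}.

In case (b), let $\nu:\tilde C\to C$ be the normalization, and let $i_0$ be the least integer with $i_0(\Theta\cdot C)\ge k''+2d^2$. The conductor $\mathfrak c$ has degree at most $2(p_a(C)-g(\tilde C))$, and $p_a(C)\le d^2/2$. By Riemann--Roch, $\Theta^{i_0}\otimes\omega_{\tilde C}^{-1}(-Z_T-\mathfrak c)$ has a nonzero section. This gives an inclusion
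\[ \nu_*\omega_{\tilde C}\otimes\Theta^{-i_0}\ \subseteq\ \II_{Z_T}/\II_C \]
with quotient of finite length. By the regularity bound of \cite{GLP}, $H^{>0}(\II_C\otimes\Theta^i)=0$ for $i\ge d$. So Lemma \ref{diag} takes care of $\II_C$ and of the finite-length quotient. It remains to exhibit $\nu_*\omega_{\tilde C}\otimes\Theta^{-i_0}$ as the generic fibre of a bounded cheap object.

Let $\mu:W\to B\times Y$ be a bounded resolution of the closure of $C$. For general $y\in Y$, the fibre $C_y$ is an integral curve through the points $y_a$, $a\in T$. By our assumption on $Y$, it is not a translate of a short elliptic curve. Hence $H\cdot C\ge1+\eta$, and
\[ \tau:=\frac{i_0(\Theta\cdot C)+\frac12}{H\cdot C}\ \le\ \frac{k''+3d^2}{1+\eta}\ \le\ k''-1. \]
On $W$ consider the nef classes $G=\tau H_x+\ell\,c_1(\OO(1))$ and $F=i_0\Theta_x$. With $h=\dim Y$,
\[ G^{h+1}-(h+1)\,G^h\cdot F\ =\ \tfrac12(h+1)\deg Y\cdot\ell^h+O(\ell^{h-1}). \]
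The implied constant is bounded, because $H\le c\Theta$. So this number is positive for some bounded $\ell$, and then $G-F$ is big by Siu's criterion \cite[Theorem 2.2.15]{PAG}. Choose an effective $\QQ$-divisor $D\equiv G-F$. It has degree $\frac12$ on $\tilde C$, so $\JJ(D)$ is trivial on $\tilde C$. Thus
\[ \mu_*\big(\omega_W\otimes\Theta_x^{-i_0}\otimes\JJ(D)\big) \]
has the required generic fibre, and it is cheap by Lemma \ref{GV}(iii).

The ideal $\JJ(D)$ depends on $H$, but it is bounded. Indeed, as $H\le c\Theta$, there is a bounded very ample bundle $P$ on $W$ with $P-G$ ample. Then $\omega_W\otimes P^{h+2}\otimes\JJ(D)$ is globally generated, by Nadel vanishing and regularity. So $\JJ(D)$ is determined by a subspace of $H^0(\omega_W\otimes P^{h+2})$.

\smallskip\noindent\emph{Step 3: clearing denominators.} Let $\cG,\cG'\in D^b(B\times Y)$. Any morphism $\cG_\kappa\to\cG'_\kappa$ extends to a morphism $\cG(-j)\to\cG'$ after multiplication by a nonzero section of some $\OO_Y(j)$. An equality of two morphisms over $\kappa$ extends in the same way. Bounded twists of cheap objects are cheap. Extending the morphisms that define the iterated extensions in Step 2, we find that $\II_{Z_T}$ is a direct summand of the generic fibre of a single cheap object. Now extend the inclusion and the projection. We obtain a nonzero section $s_T$ of bounded degree $j_T$ such that
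\[ s_T:\ \II_T\otimes\OO_Y(-j_T)\lra\II_T\otimes\OO_Y \]
factors through an object of cost $|T|-1$.

Take the tensor product of these factorizations on $B\times B^S$, together with the sheaves $\delta_a^*\II_0$ for $a$ in the remainder. Each $T$ saves $1$, while the cost of the remainder is at most a constant. So the total cost is at most $k-2$ once $k$ exceeds a constant, independent of $Y$. Finally, $\OO_Y$ is a direct summand of each of its derived tensor powers, by the unit and multiplication maps. The lemma follows with $s=\prod s_T$.
\end{proof}

This proves Proposition \ref{inside}, and with it the sufficiency of the condition in Theorem \ref{B}.

\section{Complements}

We first finish the proofs of the statements in the Introduction.

\begin{proof}[Necessity in Theorem \ref{B}]
Let $E$ be an elliptic curve of degree $d=L\cdot E\le p+2$, translated so as to pass through $0$. Apply \eqref{points} and \eqref{IB} to the class $L/p$. For $p$ large we get $H^1(\II_E\otimes\II_x\otimes L)=0$ for all $x\in A$, so $\II_E\otimes L$ is globally generated. Thus, in the embedding defined by $L$, the linear span of $E$ meets $A$ exactly in $E$. A general hyperplane $\Lambda$ of this span has dimension at most $d-2\le p$, and meets $A$ in $d$ points. But by \cite[Theorem 1.1]{EGHP}, property $(N_p)$ implies that a finite section by a linear space $\Lambda$ of dimension at most $p$ has length at most $\dim\Lambda+1$. So $(N_p)$ fails.
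\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By \eqref{ohta} we have $\eps(A,L)\ge\frac{3p}{4g}$. A non-elliptic curve $C$ through $0$ generates an abelian subvariety $B$ of dimension $b\ge2$. Applying \eqref{pfaffian} to the class of $C$ in $B$, and comparing arithmetic and geometric means, gives Debarre's inequality $L\cdot C\ge b\,\chi(L|_B)^{1/b}$ \cite{Deb}. Since $b^b/b!\ge2^{b-1}\ge2^{b/2}$,
\[ L\cdot C\ \ge\ \sqrt2\cdot\tfrac34\,p\ >\ \tfrac{21}{20}\,p. \]
So Theorem \ref{B} applies with $\eta=1/(20g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Put $c_g=p_1(g)+2$ and $p'=\max\{p,p_1\}$. Then $\eps(A,L)>p'+2$, so $L^b\cdot B>(p'+2)^b$ for every abelian subvariety $B$ of dimension $b\ge1$. Corollary \ref{C} gives $(N_{p'})$, and hence $(N_p)$.
\end{proof}

\begin{remark}\label{sharp}
Neither term in Theorem \ref{A} can be dispensed with. Let $A=E\times A'$, and let $L$ be the exterior product of a bundle of degree $p+2$ on $E$ with a sufficiently ample bundle on $A'$. Then $\eps(A,L)=p+2$, and $(N_p)$ fails for $p\ge1$ by the argument for necessity above. On the other hand, a very general principal polarization $\Theta$ has $\eps(A,\Theta)\ge\frac14(2\,g!)^{1/g}$ by \cite{Lengths}, and $\Theta^2$ is not very ample. Hence $\max\{2,c_g\}>g/(2e)$. We do not know whether $c_g$ can be taken linear in $g$.
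\end{remark}

\begin{remark}
In Theorem \ref{B} it would not be enough to ask that the non-elliptic curves, too, have degree at least $p+3$. Let $A$ be the Jacobian of a very general curve $C$ of genus $2$, let $L=\OO_A(mC)$ with $m\ge3$, and put $p=2m-3$. Then $\eps(A,L)\ge p/2$, and every curve has degree at least $2m=p+3$. But $\II_C\otimes L$ is globally generated, and a hyperplane section of $C$ consists of $2m$ points in a linear space of dimension at most $p$. So $(N_p)$ fails, again by \cite{EGHP}.
\end{remark}

\begin{thebibliography}{EGHP}

\bibitem[Ca]{Caucci} F. Caucci, \emph{The basepoint-freeness threshold and syzygies of abelian varieties}, Algebra Number Theory \textbf{14} (2020).

\bibitem[Ch]{Chr} J. D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998).

\bibitem[CEL]{CEL} S. D. Cutkosky, L. Ein and R. Lazarsfeld, \emph{Positivity and complexity of ideal sheaves}, Math. Ann. \textbf{321} (2001).

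\bibitem[De]{Deb} O. Debarre, \emph{Degrees of curves in abelian varieties}, Bull. Soc. Math. France \textbf{122} (1994).

\bibitem[EL]{EL} L. Ein and R. Lazarsfeld, \emph{A geometric effective Nullstellensatz}, Invent. Math. \textbf{137} (1999).

\bibitem[ELY]{ELY} L. Ein, R. Lazarsfeld and D. Yang, \emph{A vanishing theorem for weight-one syzygies}, Algebra Number Theory \textbf{10} (2016).

\bibitem[EGHP]{EGHP} D. Eisenbud, M. Green, K. Hulek and S. Popescu, \emph{Restricting linear syzygies: algebra and geometry}, Compos. Math. \textbf{141} (2005).

\bibitem[GLP]{GLP} L. Gruson, R. Lazarsfeld and C. Peskine, \emph{On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. \textbf{72} (1983).

\bibitem[Ha]{Hacon} C. Hacon, \emph{A derived category approach to generic vanishing}, J. Reine Angew. Math. \textbf{575} (2004).

\bibitem[HT]{HT} J.-M. Hwang and W.-K. To, \emph{Buser--Sarnak invariant and projective normality of abelian varieties}, in Complex and Differential Geometry, Springer, 2011.

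\bibitem[It1]{Ito1} A. Ito, \emph{A remark on higher syzygies on abelian surfaces}, Comm. Algebra \textbf{46} (2018).

\bibitem[It2]{Ito2} A. Ito, \emph{Basepoint-freeness thresholds and higher syzygies on abelian threefolds}, Algebr. Geom. \textbf{9} (2022).

\bibitem[Ji]{Jiang} Z. Jiang, \emph{Cohomological rank functions and syzygies of abelian varieties}, Math. Z. \textbf{300} (2022).

\bibitem[JP]{JP} Z. Jiang and G. Pareschi, \emph{Cohomological rank functions on abelian varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem[KL]{KL} A. K\"uronya and V. Lozovanu, \emph{A Reider-type theorem for higher syzygies on abelian surfaces}, Algebr. Geom. \textbf{6} (2019).

\bibitem[La1]{Lengths} R. Lazarsfeld, \emph{Lengths of periods and Seshadri constants of abelian varieties}, Math. Res. Lett. \textbf{3} (1996).

\bibitem[La2]{PAG} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

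\bibitem[LPP]{LPP} R. Lazarsfeld, G. Pareschi and M. Popa, \emph{Local positivity, multiplier ideals, and syzygies of abelian varieties}, Algebra Number Theory \textbf{5} (2011).

\bibitem[LSW]{LSW} C. Li, L. Song and X. Wang, \emph{Syzygies of polarized abelian surfaces: a Reider-type criterion}, arXiv:2608.27921.

\bibitem[Na]{Nak} M. Nakamaye, \emph{Seshadri constants on abelian varieties}, Amer. J. Math. \textbf{118} (1996).

\bibitem[Oh]{Ohta} R. Ohta, \emph{On Seshadri constants of non-simple abelian varieties}, arXiv:1909.13461.

\bibitem[Or]{Orlov} D. Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009).

\bibitem[PP]{PP} G. Pareschi and M. Popa, \emph{Regularity on abelian varieties III: relationship with generic vanishing and applications}, in Grassmannians, Moduli Spaces and Vector Bundles, Amer. Math. Soc., 2011.

\bibitem[Ro]{Rojas} A. Rojas, \emph{The basepoint-freeness threshold of a very general abelian surface}, Selecta Math. \textbf{28} (2022).

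\end{thebibliography}

\end{document}
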